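\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\E{\mathbb E}\def\Pr{\mathbb P}
\def\FF{\mathfrak F}\def\GG{\mathfrak G}\def\MI{\mathbf I}
\def\bu{\mathbf u}\def\bv{\mathbf v}\def\bx{\mathbf x}
\def\sN{\mathsf N}\def\tr{\operatorname{tr}}

\title[Circle extensions of cat maps]{Square-root decay of correlations\\ in circle extensions of cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the circle extension of a hyperbolic automorphism of $\T^2$, with expansion rate $\lambda$, by a trigonometric polynomial $\tau$. For \emph{every} $\tau$ that is not cohomologous to a constant, we show that the high Fourier modes along the fibre decay at the rate $\lambda^{-1/2+\epsilon}$. The exponent $1/2$ in our estimate is optimal. Consequently, correlations are described by finitely many resonances up to an error of that order. These systems have no invariant contact structure, and no genericity is assumed.
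\end{abstract}
\maketitle

\section{Introduction}
Anosov flows and circle extensions of Anosov maps have a neutral direction, and their rate of mixing depends on what happens to functions that oscillate rapidly in that direction. Dolgopyat \cite{D1,D2} showed how non-integrability of the strong foliations produces cancellation for such functions. Tsujii and Zhang \cite{TZ1} proved exponential mixing for all smooth mixing Anosov flows in dimension three, and recently quasi-compactness in the generic conservative case \cite{TZ2}. These arguments give a small rate that depends on the system. One expects much more. The cancellation should be as strong as it is for random phases, so that, apart from finitely many resonances, correlations decay at least like the inverse square root of the expansion rate. (See \cite{FW} for a discussion of this conjecture.)

The square-root bound is known in two kinds of situations. For non-invertible expanding models it holds under a transversality condition, which is generic: see Tsujii \cite{T1}, Faure \cite{F2} and Nakano, Tsujii and Wittsten \cite{NTW}. For invertible systems it holds in the presence of an invariant contact form: see Faure \cite{F1}, Tsujii \cite{T2} and Faure and Tsujii \cite{FT}. The simplest invertible systems without such a form are the extensions of cat maps on the trivial circle bundle. Here the curvature of the sum of the strong bundles is only a distribution, with mean zero. Naud \cite{N} gave lower bounds for the resonances of circle extensions of Anosov maps. To our knowledge, the literature contains no upper bound independent of the extension, and no example satisfying the square-root bound.

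In this paper we prove the square-root bound for all non-trivial extensions by trigonometric polynomials. Fix $A\in SL(2,\Z)$ with eigenvalues $\lambda>1>\lambda^{-1}>0$ and unit eigenvectors $e_u,e_s$. For a real trigonometric polynomial $\tau$ on $\T^2=\R^2/\Z^2$, put
\[
F_\tau:\T^2\times\R/\Z\to\T^2\times\R/\Z,\qquad F_\tau(z,s)=(Az,s+\tau(z)).
\]
We call $\tau$ \emph{non-trivial} if it is not of the form $\varphi\circ A-\varphi+\mathrm{const}$ with $\varphi$ continuous. An example is $\cos 2\pi z_1$. We write $\tau^{(n)}=\sum_{k=0}^{n-1}\tau\circ A^k$, and $\|u\|_W$ for the sum of the absolute values of the Fourier coefficients of $u$.

\begin{theorem}\label{th1}
Let $\tau$ be a non-trivial trigonometric polynomial and $\epsilon>0$. There exists $\nu_0$ such that, for all real $\nu$ with $|\nu|\ge\nu_0$ and all $n\ge0$,
\[
\left|\int_{\T^2}e^{i\nu\tau^{(n)}}\,u\cdot v\circ A^n\,dz\right|\le|\nu|\,\lambda^{-(1/2-\epsilon)n}\,\|u\|_W\|v\|_W .
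\]
\end{theorem}

The exponent $1/2$ cannot be increased, for any $\tau$ and any $|\nu|\ge1$. Indeed, the derivatives of $e^{i\nu\tau^{(n)}}$ along $e_u$ and $e_s$ are $O(|\nu|\lambda^n)$ and $O(|\nu|)$. Half of its $L^2$ mass is therefore carried by $O(\nu^2\lambda^n)$ frequencies, and one of its Fourier coefficients has modulus at least $\mathrm{const}\cdot|\nu|^{-1}\lambda^{-n/2}$.

We will deduce Theorem \ref{th1} from an estimate on the temporal distance function
\[
\Delta_z(x,y)=\sum_{k\in\Z}\big[\tau A^k(z+xe_u+ye_s)-\tau A^k(z+xe_u)-\tau A^k(z+ye_s)+\tau A^k(z)\big].
\]
Fix a Markov partition \cite{AW} of $\T^2$ into finitely many rectangles
\[
R_v=\{z_v+xe_u+ye_s\mid x\in I_v,\ y\in J_v\},
\]
where $I_v,J_v$ are compact intervals with left end point $0$. The next theorem says that the rough phase $\Delta$ obeys, up to $\epsilon$, the same $L^2$ bound as the phase $xy$.

\begin{theorem}\label{th2}
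Let $\tau$ be a non-trivial trigonometric polynomial and $\epsilon>0$. For every $v$, the integral operator $L^2(I_v)\to L^2(J_v)$ with kernel $\exp(i\nu\Delta_{z_v}(x,y))$ has norm $O(|\nu|^{-1/2+\epsilon})$ as $|\nu|\to\infty$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\tau$ be as above and $\rho>\lambda^{-1/2}$. There are finitely many complex numbers $\mu_j$ such that, for all $u,v\in C^\infty(\T^3)$,
\[
\int u\cdot v\circ F_\tau^n=\sum_jP_j(n)\mu_j^n+O(\rho^n),
\]
where the $P_j$ are polynomials that depend on $u$ and $v$.
\end{corollary}
\begin{proof}
Expand $u$ and $v$ in Fourier series along the fibre. The correlation becomes $\sum_{k}\int e^{2\pi ik\tau^{(n)}}u_{-k}\cdot v_k\circ A^n$. By Theorem \ref{th1}, the terms with $2\pi|k|\ge\nu_0$ add up to $O(\rho^n)$. For each of the other $k$, the operator $\varphi\mapsto e^{2\pi ik\tau}\varphi\circ A$ is bounded, with essential spectral radius less than $\rho$, on a Banach space of distributions that contains $C^\infty(\T^2)$ \cite{BT}. Its spectral decomposition gives the expansion.
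\end{proof}

The proof of Theorem \ref{th2} goes as follows. On a small rectangle, $\Delta$ is a multiple $\alpha xy$ of the area plus a term determined by local data. The coefficient $\alpha$, which we call the twist, is a Birkhoff sum. Suppose that the best exponent valid on all rectangles is smaller than claimed. An inequality for Schatten norms then shows that it can be attained only if the twist lies in a very small exceptional set. This produces an invariant measure of positive entropy for which the twist is exceptional at arbitrarily fine scales. We show that such a measure does not exist.

Several ingredients have precedents. Submultiplicativity across scales was used for the fractal uncertainty principle by Dyatlov and Jin \cite{DJ}. The use of the Lieb--Thirring inequality to make Schatten norms multiplicative is due to King \cite{K}. The scale-by-scale entropy argument in Appendix \ref{apA} is in the spirit of Hochman \cite{H}.

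\begin{remark}
We do not treat general analytic $\tau$, non-linear base maps or flows. The finiteness of the Fourier expansion of $\tau$ is essential in Appendix \ref{apB}. The optimality noted above concerns the estimate in Theorem \ref{th1}. We do not prove that resonances accumulate on the circle of radius $\lambda^{-1/2}$.
\end{remark}

\section{Proof of Theorem \ref{th1}}
In this section we assume Theorem \ref{th2}.

\subsection{Coding and multipliers}
Consider the graph with vertices $v$ and with one edge $e$ from $v$ to $v'$ for each component of $\operatorname{int}R_v\cap A^{-1}\operatorname{int}R_{v'}$. On that component, $A$ has the form $(x,y)\mapsto(\lambda(x-d(e)),\lambda^{-1}(y+d'(e)))$. Let $\Sigma$ be the space of bi-infinite paths $w=(w_k)$, with the shift $\sigma$. Edges will be called letters. The point $\pi(w)\in\T^2$ lies in the rectangle of the initial vertex of $w_0$ and has coordinates
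\begin{equation}\label{xy}
x=\sum_{k\ge0}\lambda^{-k}d(w_k),\qquad y=\sum_{k\ge1}\lambda^{-k}d'(w_{-k}).
\end{equation}
Fixing $w_{-t},\dots,w_{j-1}$ defines a \emph{cylinder}. This is a rectangle with sides comparable to $\lambda^{-j}$ and $\lambda^{-t}$, and its (lower left) corner is obtained by truncating (\ref{xy}). Lebesgue measure corresponds to a stationary Markov measure on $\Sigma$.

Put $\kappa=\partial_x\partial_y\tau$. For a rectangle $R$ with sides $r,r'$ parallel to $e_u,e_s$, put $|R|=rr'$ and
\[
\Omega(R)=\sum_{k\in\Z}\int_{R}\kappa\circ A^k\,dx\,dy .
\]
Thus $\Omega$ is additive and $A$-invariant, and $\Delta_{z_v}(x,y)=\Omega([0,x]\times[0,y])$. For $q\in2\pi\Z^2\setminus\{0\}$, the numbers $q_u=q\cdot e_u$ and $q_s=q\cdot e_s$ do not vanish. The $k$-th term of $\Omega(R)$ is a linear combination, with bounded coefficients, of the finitely many products
\begin{equation}\label{prod}
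\int e^{iq_u\lambda^kx}dx\cdot\int e^{iq_s\lambda^{-k}y}dy=O\big(\min\{r,\lambda^{-k}\}\big)\cdot O\big(\min\{r',\lambda^{k}\}\big).
\end{equation}

For a function $\phi$ of several variables, let $\|\phi\|_\otimes$ be the infimum of $\sum|c_j|$ over the expansions $\phi=\sum c_j\phi_j$ in which each $\phi_j$ is a finite product of functions of single variables bounded by $1$. This norm is submultiplicative, so $\|e^{i\phi}\|_\otimes\le\exp\|\phi\|_\otimes$. Multiplying a kernel $K(x,y)$ by $\phi(x,y)$ increases its operator norm at most by the factor $\|\phi\|_\otimes$.

\subsection{A transfer operator on blocks}
We may assume that $\nu>0$ is large and $\epsilon<1/2$. Let $m$ be the least integer such that $m\ge\log_\lambda\nu$ and $\nu m\lambda^{-m}\le1$. Cut $w$ into the blocks $W_j=(w_{jm},\dots,w_{jm+m-1})$, and regard these as the variables in the definition of $\|\cdot\|_\otimes$. By (\ref{xy}), every character of $\T^2$ has norm at most $1$. Hence $\|u\cdot v\circ A^n\|_\otimes\le\|u\|_W\|v\|_W$.

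Let $jm\le k<(j+1)m$ and let $(x,y)$ be the coordinates of $\pi(\sigma^kw)$. Let $x_0,y_0$ be the parts of the sums (\ref{xy}) that involve only $W_j$, and $x_1,y_1$ the parts that involve only $W_{j-1},W_j,W_{j+1}$. The three quantities $\|x-x_1\|_\otimes$, $\|y-y_1\|_\otimes$ and $\|x-x_0\|_\otimes\|y-y_0\|_\otimes$ are $O(\lambda^{-m})$. Expanding $\tau$ into characters, we get
\[
\|\tau(x,y)-\tau(x_1,y_0)-\tau(x_0,y_1)+\tau(x_0,y_0)\|_\otimes\le C\lambda^{-m}.
\]
We sum this over $0\le k<n$. Up to an error of norm $Cn\lambda^{-m}$ and up to functions of single blocks, $\tau^{(n)}$ equals $\sum_j\Phi_j(W_j,W_{j+1})$. If both blocks lie in the time interval $[0,n)$, then
\[
\Phi_j(W,W')=\Phi(W,W'):=\sum_{-m\le k<m}\tau A^k(\bar x,\bar y),
\]
where $(\bar x,\bar y)$ is the corner of the cylinder with past $W$ and future $W'$.

Consider the operator $\mathcal T\varphi(W)=\E[e^{i\nu\Phi(W,W')}\varphi(W')\mid W]$ on the $L^2$ space of one block. Given the vertex $v$ between $W$ and $W'$, these blocks are functions of independent uniform points $y\in J_v$ and $x\in I_v$. By (\ref{prod}), $\Phi$ differs from $\Delta_{z_v}(x,y)$ by a function of $x$, a function of $y$, and a term of $\otimes$-norm $O(m\lambda^{-m})$ in the two variables $x,y$. So Theorem \ref{th2} gives $\|\mathcal T\|\le\lambda^{-m/2+o(m)}$.

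By the Markov property, the integral of $\prod_je^{i\nu\Phi_j}$ against a product of functions of single blocks bounded by $1$ is a matrix element of a product of contractions. At least $n/m-2$ of these contractions are equal to $\mathcal T$. The error term costs a factor $\exp(C\nu n\lambda^{-m})\le e^{Cn/m}$. Hence, for large $\nu$, the integral in Theorem \ref{th1} is at most $C\lambda^{-(1/2-\epsilon)(n-2m)}\|u\|_W\|v\|_W$. Since $\lambda^m=O(\nu\log\nu)$, the theorem follows.

\section{Proof of Theorem \ref{th2}}
\subsection{Notation}
A \emph{window} consists of a cylinder $R=I\times J$ (possibly one of the $R_v$) and numbers $\xi>0$ and $\beta\in\R$. Let $z_R=(x_R,y_R)$ be the corner of $R$, and put $\Omega_\beta(\cdot)=\Omega(\cdot)+\beta|\cdot|$. The \emph{kernel}, the \emph{twist} and the \emph{size} of the window are
\begin{gather*}
K(x,y)=\exp\big(i\xi\Omega_\beta([x_R,x]\times[y_R,y])\big),\\
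\alpha(R)=\beta+\sum\nolimits_k^*\kappa(A^kz_R),\qquad s(R)=\xi|R|(1+|\alpha(R)|).
\end{gather*}
Here $\sum^*$ is the sum over those $k$ for which both sides of $A^kR$ are at most $1$.

Appending $j$ letters on the right of the word of $R$ and $t$ letters on the left, and keeping $\xi$ and $\beta$, we get a sub-window $R'$ of \emph{depth} $(j,t)$. Its kernel is the restriction of $K$, up to unimodular functions of $x$ and of $y$. Since $\sum^*\operatorname{diam}A^kR\le C$, we have
\begin{equation}\label{size}
|\alpha(R')-\alpha(R)|\le C(1+j+t),\qquad
\left(\frac{\lambda^{j+t}s(R')}{s(R)}\right)^{\pm1}\le C(1+j+t).
\end{equation}
The sub-windows of depth $(j,t)$ are products $a\times c$ of \emph{cells} $a\subset I$ and $c\subset J$. We write $\bar x,\bar y$ for the left end points of the cells that contain $x,y$.

\begin{lemma}\label{mult}
As a function of $(x,y)\in R$,
\[
\big\|\Omega_\beta([\bar x,x]\times[\bar y,y])-\alpha(R)(x-\bar x)(y-\bar y)\big\|_\otimes\le C(1+j+t)\lambda^{-j-t}|R| .
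\]
\end{lemma}
\begin{proof}
For the $k$ that occur in $\sum^*$, replace both exponentials in (\ref{prod}) by their values at $z_R$. This produces the term with $\alpha(R)$, and errors of norm $O(\lambda^{-j-t}|R|\operatorname{diam}A^kR)$. The other $k$ satisfy $\lambda^{-k}<|I|$ or $\lambda^k<|J|$. For these we sum the bound in (\ref{prod}).
\end{proof}

The \emph{$n$-type} of a word of length greater than $12n$ consists of its first $6n$ and its last $6n$ letters.

\begin{lemma}\label{local}
Suppose that two windows have the same $n$-type, the same twist and the same value of $\xi|R|$, and that this value is $O(\lambda^n)$. If both rectangles are identified affinely with $[0,1]^2$, the two kernels differ uniformly by $O(\lambda^{-n})$.
\end{lemma}
\begin{proof}
In the affine coordinates $(X,Y)$, write $|R|^{-1}\Omega_\beta-\alpha(R)XY$ as a sum over $k$. As in the last proof, a term whose index is at distance $d$ from the nearer end of the word is $O(\lambda^{-d})$. If $d\le3n$, the type determines the corner and the sides of $A^kR$, and hence this term, up to $O(\lambda^{-3n})$. So the phases differ by $O(n\lambda^{-2n})$.
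\end{proof}

\subsection{Three lemmas on Schatten norms}
From now on, a kernel on $I\times J$ acts from $L^2(I)$ to $L^2(J)$, where both intervals carry the \emph{normalized} Lebesgue measure. For $E\subset I$, we write $|E|$ for the normalized measure. The restriction $K|_{R'}$ is normalized with respect to $R'$. We fix an integer $p\ge2$, to be specified later, on which constants may depend. Put
\[
Z(K)=\sup_{E\subset I,\ |E|>0}|E|^{-1}\tr(K1_EK^*)^p .
\]
The trace is the $2p$-th power of a Schatten norm of $K1_E$. Hence $Z^{1/2p}$ is a norm, and $Z(\phi K)\le\|\phi\|_\otimes^{2p}Z(K)$.

\begin{lemma}\label{norms}
{\rm(a)} $\|K\|^{2p}\le Z(K)\le\|K\|^{2p-2}\sup|K|^2\le\sup|K|^{2p}$.

{\rm(b)} If $I'\subset I$ has relative length $\theta$, then $\|K1_{I'}\|^2=\theta\|K|_{I'\times J}\|^2$ and $Z(K|_{I'\times J})\le\theta^{1-p}Z(K)$.

{\rm(c)} If $I$ is cut into intervals $I_i$, then $Z(K)\le\max_iZ(K|_{I_i\times J})$. The same holds for the operator norm.
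\end{lemma}
\begin{proof}
For (a), take $E=I$ in one direction, and use $\tr K1_EK^*\le|E|\sup|K|^2$ in the other. Claim (b) is a rescaling. For (c), let $Z$ be the maximum and $\theta_i=|I_i|$. By the triangle inequality and concavity, the Schatten $p$-norm of $K1_EK^*$ is at most $\sum_i\theta_i(Z|E\cap I_i|/\theta_i)^{1/p}\le(Z|E|)^{1/p}$. The operator norm is treated in the same way.
\end{proof}

By (\ref{size}), a window of size at least $\lambda^n$ can be cut into sub-windows $I_i\times J$ with sizes in $[\lambda^n,C\lambda^n]$. We call this \emph{trimming}. By Lemma \ref{norms}(c), it is enough to estimate the pieces.

\begin{lemma}\label{diag}
Let $I$ be cut into cells of measure at least $1/M$. Let $K$ be a random kernel that is constant in $x$ on each cell, and suppose that $\E\tr(K1_EK^*)^p\le Z|E|$ for all unions of cells $E$. Then there are non-random unions of cells $I=E_1\supset\dots\supset E_{i_0+1}=\emptyset$, with $i_0\le1+\log_2M$, such that the diagonal $D_i(x)$ of the kernel of $(1_{E_i}K^*K1_{E_i})^p$ satisfies
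\[
\E D_i(x)\le2Z\quad\text{for }x\in E_i\setminus E_{i+1}.
\]
Moreover $\tr(K1_EK^*)^p\le\int_ED_i$ for every measurable $E\subset E_i$.
\end{lemma}
\begin{proof}
Put $E_{i+1}=\{x\in E_i\mid\E D_i(x)>2Z\}$. Markov's inequality gives $|E_{i+1}|\le|E_i|/2$. The last claim is the inequality $\tr(1_EQ1_E)^p\le\tr1_EQ^p$ for $Q\ge0$. It follows from Jensen's inequality in an eigenbasis of $1_EQ1_E$.
\end{proof}

We will use the Araki--Lieb--Thirring inequality \cite{Ar}: for matrices $P,Q\ge0$ and $r\ge1$,
\begin{equation}\label{ALT}
\tr(Q^{1/2}PQ^{1/2})^p\le\tr(Q^{r/2}P^rQ^{r/2})^{p/r}.
\end{equation}

\begin{lemma}\label{split}
Suppose $(1+j+t)s(R)\le\lambda^{j+t}$, and consider the cells of depth $(j,t)$. Let $W'$ and $W''$ be functions on $R$ with values in $\{0,1\}$. Assume that $W'$ is constant in $y$ on each $c$, and that $W''$ is constant in $x$ on each $a$. Then
\[
Z(KW'W'')\le(2+j)^{C}\max_aZ(KW'|_{a\times J})\cdot\max_cZ(KW''|_{I\times c}).
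\]
The same holds with $\|\cdot\|^2$ in the place of $Z$.
\end{lemma}
\begin{proof}
By the additivity of $\Omega_\beta$ and Lemma \ref{mult},
\[
K(x,y)=K(x,\bar y)\,\overline{K(\bar x,\bar y)}\,K(\bar x,y)\,e^{i\phi(x,y)},\qquad\|\phi\|_\otimes\le C.
\]
We discard $e^{i\phi}$ at the cost of a constant. The operator with kernel $KW'W''$ then factors as $G''\vartheta G'$ through the space of functions of $(a,c)$, regarded as a subspace of $L^2(R)$. Here $\vartheta$ is multiplication by $\overline{K(\bar x,\bar y)}$, and $G'=\bigoplus_aG'_a$, $G''=\bigoplus_cG''_c$. The block $G'_a$ has the kernel $K(x,\bar y)W'$ on $a\times J$, and $G''_c$ has the kernel $K(\bar x,y)W''$ on $I\times c$. By the same identity, these two kernels agree with the restrictions of $KW'$ and $KW''$ up to unimodular factors of bounded $\otimes$-norm. This proves the claim on operator norms.

Put $Z'=\max Z(G'_a)$ and $Z''=\max Z(G''_c)$. Apply Lemma \ref{diag} to each $G''_c$, and let $\chi_i(a,c)$ be the indicator of $a\subset E_i(c)\setminus E_{i+1}(c)$. There are $O(1+j)$ indices $i$. So it is enough to estimate $G''\vartheta\chi_iG'1_E$ for one $i$ and one $E\subset I$. Put
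\[
P=\chi_iG'1_E(G')^*\chi_i=\bigoplus_aP_a,\qquad Q=\bigoplus_cQ_c,\quad Q_c=1_{E_i(c)}(G''_c)^*G''_c1_{E_i(c)}.
\]
We write matrix entries in the orthonormal bases given by the cells. Then
\begin{equation}\label{PQ}
\tr P_a^p\le Z'\,\frac{|E\cap a|}{|a|},\qquad Q_c^p(a,a)\le2Z''|a|\ \text{ if }\chi_i(a,c)=1,
\end{equation}
and the row $c$ of $P_a$ vanishes if $\chi_i(a,c)=0$. By (\ref{ALT}) with $r=p$, the trace we have to estimate satisfies
\begin{equation}\label{trace}
\tr(Q^{1/2}\vartheta P\vartheta^*Q^{1/2})^p\le\sum_{a,c}Q_c^p(a,a)P_a^p(c,c)\le2Z'Z''|E|.
\end{equation}
This finishes the proof.
\end{proof}

Let $\mathcal N(n)$ and $\mathcal Z(n)$ be the suprema of $\|K\|^2$ and of $Z(K)$ over all windows of size at least $\lambda^n$. Both are non-increasing and at most $1$. Let $n=n'+n''+3g$ be large, where $g=\lceil\sqrt{n'+n''}\rceil$. Trim a window of size at least $\lambda^n$, and apply Lemma \ref{split} with $t=n'+2g$ and $j=n''+2g$. By (\ref{size}), the windows $a\times J$ and $I\times c$ have sizes at least $\lambda^{n'}$ and $\lambda^{n''}$. Hence
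\begin{equation}\label{submult}
\mathcal Z(n)\le n^C\mathcal Z(n')\mathcal Z(n''),\qquad\mathcal N(n)\le n^C\mathcal N(n')\mathcal N(n'').
\end{equation}
If we join $k$ copies of a large number $n'$ along a balanced binary tree, the total length is $kn'(1+O(1/\sqrt{n'}))$ and the total loss is $(n')^{O(k)}$. As in Fekete's lemma, it follows that the limits
\[
b=-\lim_{n\to\infty}n^{-1}\log_\lambda\mathcal N(n),\qquad\zeta=-\lim_{n\to\infty}n^{-1}\log_\lambda\mathcal Z(n)
\]
exist in $[0,\infty]$. The number $b$ does not depend on $p$, and $\zeta\le pb$ by Lemma \ref{norms}(a).

Theorem \ref{th2} follows if $b\ge1$. So we \emph{assume $b<1$} and derive a contradiction. Put $\delta=(1-b)/32$ and fix $p$ with $(p-1)\delta\ge1$. Then
\begin{equation}\label{zeta}
\zeta+1\le pb+1\le p-1 .
\end{equation}

\subsection{Perturbations of the twist}
In this subsection we consider windows for which $\xi|R|$ is comparable to $\lambda^n$, with fixed constants. We write $K_\alpha$ for the kernel obtained when $\beta$ is adjusted so that the twist equals $\alpha$. The next lemma is the main step of the proof.

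\begin{lemma}\label{core}
Uniformly in the window, in $|\alpha_0|\le2n^2$ and in $E\subset I$, the average of $\tr(K_\alpha1_EK_\alpha^*)^p$ over $\alpha\in\alpha_0+[0,\lambda^{-3n/4}]$ is at most $\lambda^{-(\zeta+\delta)n+o(n)}|E|$.
\end{lemma}
\begin{proof}
We follow the proof of Lemma \ref{split} for $K_{\alpha_0}$, with $j=t=\lceil n/2+\sqrt n\rceil$ and $W'=W''=1$. The windows $a\times J$ and $I\times c$ have size $\lambda^{n/2+o(n)}$, so $Z',Z''\le\lambda^{-\zeta n/2+o(n)}$.

Place the origin at $z_R$ and put $\gamma=\alpha-\alpha_0$. Then $K_\alpha=K_{\alpha_0}e^{i\gamma\xi xy}$ and $\|\gamma\xi(xy-\bar x\bar y)\|_\otimes=O(\lambda^{-n/4})$. Thus, at the cost of a constant, the only effect of $\gamma$ is to multiply $\vartheta$ by $e^{i\gamma\xi\bar x\bar y}$. In particular $P$ and $Q$ do not depend on $\gamma$.

We now use (\ref{ALT}) with $r=p/2$. Put $S=Q^{p/2}$ and $T=P^{p/2}$. The left-hand side of (\ref{trace}) is at most $\tr(S\vartheta T\vartheta^*S\vartheta T\vartheta^*)$. This equals
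\[
\sum_{a,a',c,c'}S_c(a',a)T_a(c,c')S_{c'}(a,a')T_{a'}(c',c)\,e^{i\phi(a,a',c,c')}\,e^{i\gamma\xi(x_a-x_{a'})(y_c-y_{c'})},
\]
where $x_a,y_c$ are the left end points of the cells, and $\phi$ is real and independent of $\gamma$. Call two cells \emph{near} if the relative distance of their left end points is at most $\lambda^{-n/16}$. If neither $a,a'$ nor $c,c'$ are near, the average of the last factor is $O(\lambda^{-n/8})$. Using $2|uv|\le|u|^2+|v|^2$ and the symmetry $(a,c)\leftrightarrow(a',c')$, we bound the average of the sum by
\begin{equation}\label{three}
\sum_{a,a',c,c'}|S_c(a',a)|^2|T_a(c,c')|^2\big(C\lambda^{-n/8}+1_{a,a'\text{ near}}+1_{c,c'\text{ near}}\big).
\end{equation}
Without the last bracket, this is the middle term of (\ref{trace}). So the first term in the bracket gives an admissible contribution.

Let $U$ be the union of the cells near $a$. It is covered by boundedly many intervals $I'$ of depth $\lceil n/16\rceil$, and the windows $I'\times c$ have size $\lambda^{7n/16+o(n)}$. By Lemma \ref{norms}(b),
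\[
\|1_UQ_c1_U\|\le\lambda^{-n/16-7bn/16+o(n)}=\mu\lambda^{-\delta n+o(n)},\qquad\mu:=\lambda^{-(b/2+\delta)n}.
\]
Since $Q_c^{p-1}\le\mu^{-1}Q_c^p+\mu^{p-2}Q_c$ and $Q_c(a,a)\le|a|$, we obtain
\[
\sum_{a'\text{ near }a}|S_c(a',a)|^2\le\|1_UQ_c1_U\|\,Q_c^{p-1}(a,a)\le\lambda^{-\delta n+o(n)}\big(Q_c^p(a,a)+\mu^{p-1}|a|\big).
\]
The same argument in the variable $y$, with $\tr P_a\le|E\cap a|/|a|$, gives
\[
\sum_{c,c'\text{ near}}|T_a(c,c')|^2\le\lambda^{-\delta n+o(n)}\big(\tr P_a^p+\mu^{p-1}|E\cap a|/|a|\big).
\]
By the choice of $p$, we have $\mu^{p-1}\le\lambda^{-pbn/2}\le\lambda^{-\zeta n/2}$. Inserting these two estimates and (\ref{PQ}) into (\ref{three}), we get the lemma.
\end{proof}

For $x\in I$, let $e(x)$ be the word of length $n+\lceil n^{1/3}\rceil$ that specifies the cell of this depth containing $x$.

\begin{proposition}\label{except}
Let $n$ be large, and fix an $n$-type and the value of $\xi|R|$. There are sets $B(e)\subset\R$ of measure at most $\lambda^{-\delta n/3}$, each a union of intervals of the grid $\lambda^{-2n}\Z$, with the following property. For every window with these data and with $|\alpha(R)|\le n^2$,
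\[
Z\big(K\cdot1_{\{x\,\mid\,\alpha(R)\notin B(e(x))\}}\big)\le\lambda^{-(\zeta+\delta/3)n}.
\]
\end{proposition}
\begin{proof}
Choose one window with the given data. Let $\tilde K_\alpha$ be obtained from its kernel $K_\alpha$ by replacing $x$ with the left end point of its cell and rounding $\alpha$ down to the grid. By Lemmas \ref{mult} and \ref{local}, the kernel of any window with these data and twist $\alpha$ agrees with $\tilde K_\alpha$ up to a unimodular factor of bounded $\otimes$-norm and a uniform error $O(\lambda^{-n})$. This error is negligible, by Lemma \ref{norms}(a) and (\ref{zeta}).

By Lemma \ref{core}, we may apply Lemma \ref{diag} to $\tilde K_\alpha$, with $\alpha$ uniform in $[-2n^2,2n^2]$ and $Z=\lambda^{-(\zeta+\delta)n+o(n)}$. For $x\in E_i\setminus E_{i+1}$, let $B(e(x))$ be the union of the grid intervals meeting $[-n^2,n^2]$ on which $D_i(x)>\lambda^{-(\zeta+\delta/2)n}$. Markov's inequality bounds its measure. The last claim of Lemma \ref{diag} and the triangle inequality over the $O(n)$ indices $i$ give the bound on $Z$.
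\end{proof}

\subsection{A consequence of the assumption $b<1$}
Fix a large integer $n_0$, and put $n_{\ell+1}=2n_\ell+3g_\ell$ with $g_\ell=\lceil\sqrt{2n_\ell}\rceil$. Then $2^{-\ell}n_\ell$ converges. Let $m$ be large and $N=n_m$. We consider the binary tree with root $(0,m)$ in which the node $(t,\ell+1)$ has the children $(t,\ell)$ and $(t+n_\ell+2g_\ell,\ell)$. The intervals $[t,t+n_\ell)$ of the nodes of level $\ell$ are disjoint. They cover a proportion of $[0,N)$ that tends to $1$ as $\ell\to\infty$, uniformly in $m$.

By trimming, we can choose a window $R_0$ with kernel $K$ such that
\begin{equation}\label{extremal}
\lambda^N\le s(R_0)\le C\lambda^N,\qquad Z(K)\ge\lambda^{-\zeta N-o(N)}.
\end{equation}
Put $N'=\lfloor\log_\lambda(\xi|R_0|)\rfloor$, so that $N'\le N+C$. Depths are now counted from $R_0$.

For a point $(x,y)\in R_0$ and a node $(t,\ell)$, put $n=n_\ell$ and $j=\max\{0,N'-t-n\}$. Let $R$ be the sub-window of depth $(j,t)$ that contains $(x,y)$. We say that the node is \emph{good} for $(x,y)$ if either
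\begin{itemize}
\item[(i)] $|\alpha(R)|\ge\lambda^{2n}$, or
\item[(ii)] $j>0$, the word of $R$ is longer than $12n$, $|\alpha(R)|\le n^2$, and $\alpha(R)\notin B(e(x))$.
\end{itemize}
In (ii) we use the sets that Proposition \ref{except} provides for $R$. When $j>0$, the number $\xi|R|$ is comparable to $\lambda^n$, and it is determined by the window $R_0$, the level and the type of $R$.

\begin{proposition}\label{fibre}
There are $\theta>0$ and a sequence $\eta_\ell\to0$ such that the following holds for every large $\ell_1$ and all $m\ge m(\ell_1)$. We have $N'\ge N-\sqrt N$. Moreover there are a point $y$ and a set $X$ of relative measure at least $\lambda^{-(1-\theta)N}$ such that, for $x\in X$ and $\ell\le\ell_1$, the proportion of the nodes of level $\ell$ that are good for $(x,y)$ is less than $\eta_\ell$.
\end{proposition}
\begin{proof}
Fix $\ell\le\ell_1$. A \emph{pattern} prescribes which nodes of the levels $\ell,\dots,\ell_1$ are good. Fix a pattern. For a node $(t,k)$ with $k\ge\ell$, let $W$ be the indicator that this node and its descendants conform to the pattern. Let $Z(t,k)$ be the supremum of $Z(KW|_{R'})$ over the sub-windows $R'$ that have depth $t$ in $y$ and size at least $\lambda^{n_k}$. We claim that
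\begin{equation}\label{tree}
Z(t,k+1)\le n_{k+1}^C\,Z(t,k)\,Z(t',k),\qquad t'=t+n_k+2g_k.
\end{equation}
The condition at the node $(t,k+1)$ itself depends only on $x$ in $R'$, so it can be dropped. We trim and split as in the proof of (\ref{submult}), with $W'$ and $W''$ the indicators of the two children. The cells $c$ have depth $t'$, so $W'$ is constant in $y$ on them. The function $W''$ depends on $x$ only through its cell of depth $\max\{0,N'-t'+\lceil n_k^{1/3}\rceil\}$. Since $\xi|a\times c|\le s(a\times c)\le Cn_k\lambda^{-g_k}$, the cells $a$ are at least this deep. Hence Lemma \ref{split} applies, and (\ref{tree}) follows.

At the level $\ell$, with $n=n_\ell$, we always have $Z(t,\ell)\le\mathcal Z(n)$. If the pattern prescribes that the node is good, then
\begin{equation}\label{good}
Z(t,\ell)\le\lambda^{-(\zeta+\delta/4)n}.
\end{equation}
To see this, trim $R'$ and append boundedly many further letters. Each piece $R''$ then has size comparable to $\lambda^n$ and lies in one of the windows $R$ in the definition of goodness. Let $(d,0)$ be its depth in $R$.

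In case (i) we have $\xi|R''|\le C$. This is clear if $d\ge n$, and otherwise it follows from $|\alpha(R'')|\ge\lambda^{2n}-Cn$. By Lemma \ref{mult} with $j=t=0$, the kernel of $R''$ is $\exp(i\xi\alpha(R'')xy)$ up to a factor of bounded $\otimes$-norm. By Plancherel's theorem its squared norm is $O(\lambda^{-n})$. Now (\ref{good}) follows from Lemma \ref{norms}(a) and (\ref{zeta}). In case (ii), (\ref{size}) gives $\lambda^d\le n^C$, and (\ref{good}) follows from Proposition \ref{except} and Lemma \ref{norms}(b).

Let $\mathcal G_\ell\subset R_0$ be the set of points for which $\ell$ is the largest level $\le\ell_1$ with a proportion at least $\eta_\ell$ of good nodes. It is a disjoint union of at most $4^{2^{m-\ell}}$ sets given by patterns. We iterate (\ref{tree}) and sum over these patterns, to get
\[
\log_\lambda Z(K1_{\mathcal G_\ell})\le2^{m-\ell}n_\ell\,(-\zeta-\delta\eta_\ell/4+\epsilon_\ell),
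\]
where $\epsilon_\ell\to0$ does not depend on $m$, $\ell_1$ or $(\eta_k)$. Let $\eta_\ell$ tend to $0$ so slowly that the right-hand side is at most $-(\zeta+\epsilon'_\ell)N$ for some $\epsilon'_\ell>0$.

Let $\mathcal B$ be the complement of $\bigcup_{\ell\le\ell_1}\mathcal G_\ell$. By (\ref{extremal}) and the triangle inequality, $Z(K1_{\mathcal B})\ge\lambda^{-\zeta N-o(N)}$. On the other hand, $\|K1_{\mathcal B}\|^2$ is at most the relative measure of $\mathcal B$. By Lemma \ref{norms}(a) and (\ref{zeta}), this measure is therefore at least $\lambda^{-(1-\theta)N}$ with $\theta=1/p$. Fubini's theorem gives $y$ and $X$.

Finally, if $N'<N-\sqrt N$, then $|\alpha(R_0)|\ge\lambda^{\sqrt N}/C$. By (\ref{size}), all nodes of level at most $\ell_1$ would satisfy (i), and $\mathcal B$ would be empty.
\end{proof}

\subsection{The end of the proof}
Consider the homeomorphism
\[
\mathcal S(w,\omega,\alpha)=\big(\sigma w,\ \sigma\omega,\ \alpha+\kappa(\pi w)-\kappa(\pi\omega)\big)
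\]
of $\Sigma\times\Sigma\times\R/\Z$. Let $\FF$ be the $\sigma$-algebra generated by $\omega$. The following proposition will be proved in Appendix \ref{apA}. It is the only place where the non-triviality of $\tau$ is used.

\begin{proposition}\label{spread}
Let $\Pr$ be an ergodic $\mathcal S$-invariant probability measure with $h:=H(w_0\mid\FF,w_{<0})>0$, and let $C_1,c_1>0$. Let $B_n$ be a union of at most $\lambda^{(1-c_1)n}$ arcs of length $\lambda^{-n}$ that depends measurably on $\omega$ and on the letters $w_k$ with $|k|\le C_1n$. Then $\Pr(\alpha\in B_n)\to0$.
\end{proposition}

We construct a measure that contradicts it. Take $X$ and $y$ from Proposition \ref{fibre}, and choose $x\in X$ uniformly at random. For $0\le j<N'$, consider the word of the sub-window of depth $(j,N'-j)$ that contains $(x,y)$. Let $w^j$ and $\omega^j$ be the code of $(x,y)$, shifted so that the origin is at the right and at the left end of this word respectively. Let $\alpha_j$ be $\beta$ plus the Birkhoff sum of $\kappa$ along the orbit of $(x,y)$ over the times occupied by the word. Then $(w^j,\omega^j,\alpha_j\bmod1)$ is a piece of an orbit of $\mathcal S$.

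Choose $j$ uniformly and independently of $x$. Let $\Pr$ be a limit point of the laws of this triple as $\ell_1\to\infty$ and $m\to\infty$, with $m\ge m(\ell_1)$. It is $\mathcal S$-invariant.

The first $N'$ letters of $x$ have entropy at least $\theta N\log\lambda-o(N)$. Fix $L$. Since $y$ is fixed, the letters $\omega^j_k$ with $|k|\le L$ are determined by $j$, except for $O(L)$ values of $j$. We condition on $j$, use the chain rule and pass to the limit. This gives $H_\Pr(w_0\mid w_{[-L,0)},\omega_{[-L,L]})\ge\theta\log\lambda$. Hence $h>0$.

Now fix a large level $\ell$ and put $n=n_\ell$. Let $\ell'$ be the largest level with $\lambda^{2n_{\ell'}}\le n$. Suppose that $N'-j$ lies in the intervals of a node of level $\ell$ and of a node of level $\ell'$, that neither node is good, and that $j>n$. For large $m$, this holds outside an event whose probability tends to $0$ as $\ell\to\infty$. The node of level $\ell'$ gives $|\alpha_j|\le2n$. Hence the window $R$ attached to the node of level $\ell$ satisfies $|\alpha(R)|\le Cn\le n^2$. Since that node is not good, $\alpha(R)\in B(e(x))$.

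Suppose that we are given the position of $N'-j$ in the interval of the node. Then the letters of $w^j$ and $\omega^j$ with indices $|k|\le10n$ determine the type of $R$ and the word $e(x)$. As in the proof of Lemma \ref{local}, they also determine $\alpha_j-\alpha(R)$ up to $\lambda^{-2n}$. We take the union over the $n$ possible positions. Thus $\alpha_j\bmod 1$ lies in a union $B^\ell$ of at most $\lambda^{(2-\delta/4)n}$ closed arcs of length $\lambda^{-2n}$, taken from a fixed finite cover of the circle, and $B^\ell$ is a function of these letters.

For each $\ell$ there are only finitely many such functions. So we may assume that they stabilize along the sequence that defines $\Pr$. The condition $\alpha\in B^\ell$ is closed, and therefore $\Pr(\alpha\in B^\ell)\to1$ as $\ell\to\infty$. Along a subsequence of $\ell$, the same holds for almost every ergodic component of $\Pr$. The relative entropy $h$ is the average of the relative entropies of the components, so we may choose such a component with $h>0$. This contradicts Proposition \ref{spread}. Hence $b\ge1$, and Theorem \ref{th2} is proved.

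\appendix
\section{Proof of Proposition \ref{spread}}\label{apA}
In the appendices, all entropies and all mutual informations $\MI$ are conditioned on $\FF$. We write $(x,y)$ for the coordinates of $\pi w$, and put $\bu=w_{[0,L)}$ and $\bv=w_{[-L,0)}$. We use the following standard facts on entropy relative to a factor (see \cite{Do}). First,
\[
H(\bu)=hL+o(L),\qquad H(\bu\mid w_{<0})=H(\bv\mid w_{\ge0})=hL.
\]
Second, by the conditional Shannon--McMillan theorem, $-L^{-1}\log\Pr(\bu\mid\FF)\to h$ in probability, and likewise for $\bv$. Put
\[
\alpha^-=\alpha-\sum_{k<0}\big[\kappa A^k(x,y)-\kappa A^k(0,y)\big],\qquad
\alpha^+=\alpha+\sum_{k\ge0}\big[\kappa A^k(x,y)-\kappa A^k(x,0)\big].
\]
Let $\Theta(x,y)$ be the sum of the two series, so that $\alpha^+=\alpha^-+\Theta$. The terms are $O(\lambda^{-|k|})$ and have bounded derivatives. Hence both series are $\frac12$-H\"older on each $R_v$.

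\begin{lemma}\label{info}
{\rm(a)} $\MI(\bu;w_{<0},\alpha^-)=o(L)$ and $\MI(\bv;w_{\ge0},\alpha^+)=o(L)$.

{\rm(b)} Let $\mathfrak W_L$ be $\sigma$-algebras, possibly on extensions of the space, that determine the rectangle $R_v$ at time $0$ and satisfy $\MI(\bv;\mathfrak W_L)=o(L)$. Let $y'$ be a conditionally independent copy of $y$ given $\FF\vee\mathfrak W_L$. Then $\Pr(|y-y'|\le\lambda^{-L})\to0$. The same holds with $x,\bu$ in the place of $y,\bv$.
\end{lemma}
\begin{proof}
(a) By telescoping, $\alpha^-\circ\mathcal S^t-\alpha^-$ is a function of $\omega$ and $w_{<t}$ for $t\ge0$. Let $D$ be the cell of $\alpha^-$ in a dyadic partition of the circle. Given $\omega$ and $w_{<t}$, it determines $D\circ\mathcal S^t$ up to two choices. By stationarity,
\[
\MI(D;\bu\mid w_{<0})\le\MI(D;w_{[kL,kL+L)}\mid w_{<kL})+\log2\qquad(k\ge0).
\]
The first terms on the right have sum at most $H(D)<\infty$. So the left-hand side is at most $\log2$. Refining the partition, we get $\MI(\alpha^-;\bu\mid w_{<0})\le\log2$. Since $\MI(\bu;w_{<0})=o(L)$, the first claim follows. The second is obtained by reversing time.

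(b) The logarithm of $\Pr(\bv\mid\FF\vee\mathfrak W_L)/\Pr(\bv\mid\FF)$ has mean $o(L)$, and its negative part has mean at most $1$. Hence, with probability tending to $1$, both $\bv$ and its copy $\bv'$ have conditional probability at most $e^{-hL/2}$. Given $\bv$, the condition $|y-y'|\le\lambda^{-L}$ leaves boundedly many choices for $\bv'$.
\end{proof}

In particular, the law of $y$ given $(\omega,w_{\ge0},\alpha^+)$ and the law of $x$ given $(\omega,w_{<0})$ almost surely have no atoms.

For $\bx=(x_0,\dots,x_{l+1})$, put $\Lambda_l(\bx)\varphi=\det(1,x_j,\dots,x_j^l,\varphi(x_j))_{0\le j\le l+1}$. This functional annihilates the polynomials of degree at most $l$. On each $R_v$ we define
\[
F_1(\bx,y)=\sum_{k\in\Z}\Lambda_1(\bx)\big[\partial_y(\kappa\circ A^k)(\cdot,y)\big].
\]
Again the terms are $O(\lambda^{-|k|})$ with bounded derivatives, so $F_1$ is $\frac12$-H\"older. If $x_0,x_1,x_2$ have the same first $k$ letters, and $(x_j^*,y^*)$ are the coordinates of $A^k(x_j,y)$, then
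\begin{equation}\label{scale}
F_1(\bx,y)=\lambda^{-2k}F_1(\bx^*,y^*).
\end{equation}
The following transversality property will be proved in Appendix \ref{apB}.

\begin{lemma}\label{trans}
Let $x_0,x_1,x_2$ be conditionally independent copies of $x$ given $(\omega,w_{<0})$. Then $F_1(\bx,y)\ne0$ almost surely.
\end{lemma}

\subsection{Two pasts}
Take $L=\lceil(C_1+3)n\rceil$. Let $w'_{<0}$ be a conditionally independent copy of $w_{<0}$ given $(\omega,w_{\ge0},\alpha^+)$, with the corresponding $y'$ and $\bv'$. Then $y'\ne y$ almost surely. Put $V=\alpha^-$ and $V'=\alpha^+-\Theta(x,y')$. By Lemma \ref{info}(a),
\begin{equation}\label{indep}
\MI(\bu;\bv,\bv',V)\le\MI(\bu;\bv,V)+\MI(\bv';w_{\ge0},\alpha^+)=o(n).
\end{equation}
By symmetry, the same holds with $V'$ in the place of $V$.

Let $\GG$ be generated by $\omega,\bv,\bv'$. Let $\bar x,\bar y,\bar y'$ be the truncations of $x,y,y'$ given by $\bu,\bv,\bv'$. Put
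\[
\psi(\cdot)=\Theta(\cdot,\bar y)-\Theta(\cdot,\bar y'),\qquad\hat V=V+\psi(\bar x).
\]
The function $\psi$ is $\GG$-measurable, and $\hat V=V'+O(\lambda^{-n})$.

For $k\ge0$, the $k$-th term of $\psi$ is $O(\lambda^{-k})$ and has second derivative $O(\lambda^k)$. The terms with $k<0$ have second derivative $O(\lambda^{2k})$. Hence, on any interval of length $r$, $\psi$ is within $O(r)$ of its chord. Let $\mathsf a_k$ be the slope of the chord over the interval given by the first $k$ letters of $\bu$. Then $\mathsf a_0$ and $\mathsf a_{k+1}-\mathsf a_k$ are bounded. Put $\rho_k=\lambda^{-k}(C_0+|\mathsf a_k|)$ with a large constant $C_0$. Then
\begin{equation}\label{rho}
\lambda^{-2}\le\rho_{k+1}/\rho_k\le\lambda^{-1/2},\qquad\rho_k\le C(1+k)\lambda^{-k}.
\end{equation}

For $k\le2n$, draw two conditionally independent copies of $\bu$ given $\GG$, $V$ and $w_{[0,k)}$. Let $x_1,x_2$ be the corresponding truncated points, and $x_0=\bar x$. Put
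\[
\mathsf d_k=\max_{j=1,2}|\psi(x_j)-\psi(x_0)|\le C\rho_k.
\]
We claim that for every $\eta>0$ there is $\eta'>0$ such that, for large $n$,
\begin{equation}\label{nondeg}
\sum_{k\le2n}\Pr(\mathsf d_k<\eta'\rho_k)\le\eta n .
\end{equation}

Fix $M$, and consider the laws of $w_{[k,k+M)}$ given $(\GG,V,w_{[0,k)})$ and given $(\omega,w_{<k})$. By (\ref{indep}), Lemma \ref{info}(a), the chain rule and Pinsker's inequality, both are at total variation distance $o(1)$ from the law given $(\omega,w_{[0,k)})$, in expectation and on average over $k\le 2n$. Since $M$ is arbitrary, stationarity shows that, for $k$ uniformly distributed, $(\bx^*,y^*)$ converges in law to the pair in Lemma \ref{trans}. Hence $|F_1(\bx^*,y^*)|$ and $|x_1^*-x_0^*|$ are bounded below in probability. So is $|\bar y-\bar y'|$. By (\ref{scale}),
\[
\Lambda_1(\bx)\psi=\int_{\bar y'}^{\bar y}F_1(\bx,t)\,dt=\lambda^{-2k}(\bar y-\bar y')\big(F_1(\bx^*,y^*)+O(\lambda^{-k/2})\big).
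\]
As $|\Lambda_1(\bx)\psi|\le C\lambda^{-k}\mathsf d_k$, the variable $\lambda^k\mathsf d_k$ is bounded below in probability. We also have $\lambda^k\mathsf d_k\ge|\mathsf a_k||x_1^*-x_0^*|-C$. These two facts give (\ref{nondeg}).

\subsection{Gaussian smoothing}
Let $\sN$ be an independent standard Gaussian variable. For $r>0$, let $s_r$ and $\hat s_r$ be the logarithmic derivatives of the densities of $V+r\sN$ and $\hat V+r\sN$ on the circle, given $\GG$. We use de Bruijn's identity \cite{St}, which on the circle follows directly from the heat equation. It says that the derivative with respect to $\log r$ of the differential entropy of $V+r\sN$ given $\GG$ is $r^2\E s_r(V+r\sN)^2$.

Let $s_r^{\bu}$ be the logarithmic derivative of the density of $V+r\sN$ given $\GG$ and $\bu$. Then $s_r(V+r\sN)$ is the conditional expectation of $s_r^{\bu}(V+r\sN)$ given $\GG$ and $V+r\sN$. Subtracting two instances of de Bruijn's identity, we obtain
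\[
\int_{\lambda^{-n}}^1r^2\,\E\big|(s_r^{\bu}-s_r)(V+r\sN)\big|^2\,\frac{dr}r\le\MI(\bu;V+\lambda^{-n}\sN\mid\GG)=o(n).
\]
The same estimate holds for $\hat V$. Indeed $\hat V-V'=O(\lambda^{-n})$, so that $\MI(\bu;\hat V+\lambda^{-n}\sN\mid\GG)\le\MI(\bu;V'\mid\GG)+C$. Given $\GG$ and $\bu$, the variable $\hat V$ is a translate of $V$. Therefore
\begin{equation}\label{score}
\int_{\lambda^{-n}}^1\E\big|rs_r(V+r\sN)-r\hat s_r(V+r\sN+\psi(x_0))\big|^2\,\frac{dr}r=o(n).
\end{equation}

Now choose $r\in[\lambda^{-n},1]$ at random, with $\log r$ uniform, and put
\[
\varphi(t)=r\hat s_r(\hat V+r\sN+rt)=-t+\frac d{dt}\log\E\big[e^{-t\sN}\mid r,\GG,\hat V+r\sN\big].
\]
The second expression shows that $\varphi'(0)\ge-1$. It also shows that $\sup_{|t|\le1}|\varphi''(t)|$ is bounded in terms of the conditional expectation of $e^{2|\sN|}$. So this supremum is bounded in probability, uniformly in $n$.

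Fix small $\eta,\epsilon>0$, and let $k$ be the first index with $\rho_k\le\epsilon r$. For large $n$, (\ref{rho}) gives $k\le2n$ and $\rho_k\ge\lambda^{-2}\epsilon r$. Take the points $x_1,x_2$ drawn for this $k$. Given $r$ and $\GG$, the index $k$ is a stopping time for the letters of $\bu$. Hence each $x_j$ has the same joint law with $(r,\GG,V,\sN)$ as $x_0$, and (\ref{score}) holds for it as well.

By (\ref{rho}), each value of $k$ is taken on an interval of $\log r$ of bounded length. So (\ref{nondeg}) and (\ref{score}) show that, with probability at least $1-C\eta-o(1)$, there is $t=(\psi(x_j)-\psi(x_0))/r$ such that
\[
\lambda^{-2}\eta'\epsilon\le|t|\le C\epsilon,\qquad|\varphi(t)-\varphi(0)|=o(1).
\]
On this event $|\varphi'(0)|\le o(1)+C\epsilon\sup_{|t|\le1}|\varphi''|$. Since $\eta$ and $\epsilon$ are arbitrary, $\varphi'(0)\to0$ in probability. Integration by parts gives $\E\varphi(0)^2=-\E\varphi'(0)$. As $-\varphi'(0)\le1$, we conclude that $\E\varphi(0)^2\to0$.

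By de Bruijn's identity, the differential entropy of $\hat V+\lambda^{-n}\sN$ given $\GG$ is thus $-o(n)$. The same is true given $\GG$ and $\bu$, since the difference is a mutual information that is $o(n)$. These data determine $B_n$, and they determine $\hat V-\alpha$ up to $O(\lambda^{-n})$. If $\alpha\in B_n$ and $|\sN|\le n$, then $\hat V+\lambda^{-n}\sN$ lies in a set of measure $O(n\lambda^{-c_1n})$ determined by them. Hence the differential entropy is at most $-c_1n\log\lambda\cdot\Pr(\alpha\in B_n)+o(n)$. This proves Proposition \ref{spread}.

\section{Proof of Lemma \ref{trans}}\label{apB}
For $q\in2\pi\Z^2\setminus\{0\}$, let $\gamma(q)$ be the sum of the Fourier coefficients of $\kappa$ over the orbit of $q$ under the transpose of $A$. The number $\mu=q_uq_s\ne0$ is constant along each orbit, and $\hat\kappa(q)=-\mu\hat\tau(q)$. If $\gamma$ vanished identically, telescoping along the orbits would show that $\tau$ is trivial. So the support of $\gamma$ is a non-empty finite union of orbits. On $R_v$ we put, for $l\ge1$,
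\[
T_{l,\mu}(x,y)=\sum_{q_uq_s=\mu}\gamma(q)\,e^{iq\cdot z_v+iq_sy}\,(iq_s)^l\,\mathcal E_l(q_u,x),\qquad T_l=\sum_\mu T_{l,\mu}.
\]
Here $\mathcal E_l(q_u,x)=e^{iq_ux}$ if $|q_u|\ge1$. If $|q_u|<1$, we subtract from $e^{iq_ux}$ its Taylor polynomial of degree $l$. The terms are $O(\min\{|q_u|,|q_u|^{-l}\})$, so the series converge uniformly, and
\begin{equation}\label{KG}
\partial_xT_{l+1,\mu}=-\mu\,T_{l,\mu}.
\end{equation}
Put $F_l(\bx,y)=\Lambda_l(\bx)T_l(\cdot,y)$ and $G_l(\bx,y)=\Lambda_{l+1}(\bx)T_l(\cdot,y)$. For $l=1$ this agrees with the previous definition of $F_1$. The terms of $G_l$ are $O(\min\{|q_u|^2,|q_u|^{-l}\})$. Estimating termwise, we see that $F_l$ and $G_l$ are $\frac12$-H\"older and that $\partial_yG_l=F_{l+1}$.

Let $\mathsf m$ be the law of $x$ given $(\omega,w_{<0})$. We suppose that the lemma is false, and derive a contradiction in three steps.

\emph{Step 1: $F_1=0$ almost surely.} Put $M=\mathsf m^{\otimes3}\{F_1=0\}$. Since $\mathsf m$ has no atoms, Fubini's theorem shows that, with positive probability, $T_1(\cdot,y)$ is affine on a set $X$ with $\mathsf m(X)>0$. For $\mathsf m$-almost every $x\in X$, the conditional measure of $X$ given the first $k$ letters of $x$ tends to $1$. By (\ref{scale}), this gives $M\circ\mathcal S^k\to1$ with positive probability. The ergodic theorem then gives $\E M=1$.

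\emph{Step 2: $F_l=0$ almost surely for all $l$}, when the points $x_j$ are drawn independently from $\mathsf m$. Assume this for some $l$. By continuity, $T_l(\cdot,y)$ agrees on $\operatorname{supp}\mathsf m$ with a polynomial of degree at most $l$. Hence $G_l(\bx,y)=0$ for $l+3$ independent points $\bx$.

Let $\mathfrak W$ be generated by the first $L$ letters of these points and by the last $\lceil\sqrt L\rceil$ letters of $w_{<0}$. By conditional independence,
\[
\MI(w_{<0};\mathfrak W)\le(l+3)\,\MI(w_{<0};\bu)+O(\sqrt L)=o(L).
\]
Let $(\bx',y')$ be a conditionally independent copy of $(\bx,y)$ given $\FF\vee\mathfrak W$. Then $G_l(\bx',y')=0$, $|\bx-\bx'|=O(\lambda^{-L})$ and $|y-y'|=O(\lambda^{-\sqrt L})$. By Lemma \ref{info}(b), $|y-y'|\ge\lambda^{-L/4}$ with probability tending to $1$. On this event,
\[
|F_{l+1}(\bx,y)|\le\frac{|G_l(\bx,y')-G_l(\bx,y)|}{|y-y'|}+C|y-y'|^{1/2}\le C\lambda^{-L/4}+C\lambda^{-\sqrt L/2}.
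\]
Letting $L\to\infty$, we get $F_{l+1}=0$ almost surely.

\emph{Step 3.} We now have a point $y$ and a perfect set $X=\operatorname{supp}\mathsf m$ such that every $T_l(\cdot,y)$ agrees on $X$ with a polynomial. If a $C^1$ function vanishes on $X$, so does its derivative. We differentiate $T_{l+j}$ exactly $j$ times and use (\ref{KG}). This shows that $\sum_\mu(-\mu)^jT_{l,\mu}$ agrees on $X$ with a polynomial, for every $j\ge0$. Only finitely many $\mu$ occur, so we can invert a Vandermonde matrix. Thus each $T_{l,\mu}(\cdot,y)$ agrees on $X$ with a polynomial $P_{l,\mu}$.

Fix a value $\mu$ taken on the support of $\gamma$, and put $f_l=T_{l,\mu}(\cdot,y)-P_{l,\mu}$. By (\ref{KG}), $f_{l+1}'+\mu f_l$ is a polynomial. It vanishes on $X$, and hence everywhere. Take $x_0<x_1$ in $X$. All the $f_l$ vanish at both points, so integration by parts gives
\[
\int_{x_0}^{x_1}x^jf_1(x)\,dx=0\qquad\text{for all }j\ge0.
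\]
Hence $f_1=0$ on $[x_0,x_1]$, and $T_{1,\mu}(\cdot,y)$ is smooth there.

The frequencies $q_u$ of this function are distinct and form finitely many geometric progressions with ratio $\lambda$. So two of them satisfy $|q_u-q'_u|\ge\mathrm{const}\cdot\max\{|q_u|,|q'_u|\}$. Take $\chi\in C_c^\infty(x_0,x_1)$ with integral $1$, and integrate $T_{1,\mu}$ against $\chi(x)e^{-iq_ux}$. By smoothness the result is $O(|q_u|^{-2})$ as $|q_u|\to\infty$. By the separation of the frequencies, so is the contribution of the terms other than that of $q$. Therefore $|\gamma(q)\mu/q_u|=O(|q_u|^{-2})$. This is impossible, because $\gamma$ is a non-zero constant along an orbit on which $|q_u|$ is unbounded. The lemma is proved.

\end{document}
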